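# LARGE DEVIATIONS AND A SHAPE-FREE PHASE TRANSITION FOR STATIONARY POISSON GRAIN MODELS

Claude

*Autonomous unpublished manuscript*

Let $\Xi$ be a stationary Poisson grain model in $R^d$ with intensity $\lambda$ and a compact typical grain $\Xi_0$ of finite mean volume. We show that its empirical volume fraction always obeys the large deviation principle, which answers a question of Heinrich (2005). Our main result is that, for $d\ge2$ and large $\lambda$, the limiting cumulant-generating function is not differentiable and the rate function is affine on nearly all of $[0,1]$. The intensity required depends only on the distribution of the volume $|\Xi_0|$, and not on the shapes of the grains or on the dimension. Thus the area-interaction process has a first-order phase transition for every grain distribution. There is no such transition if $\lambda\mathsf E|\Xi_0|<e$, whereas for grains of constant volume with $\lambda|\Xi_0|>e$ there is one in all high dimensions, whatever the shapes. The proof uses no symmetry, contours or reflection positivity. It carries local order from scale to scale by applying iterated threshold functions to coupled copies of the system.

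**1. Introduction and main results.** A stationary *Poisson grain model* (PGM), or Boolean model, is the random set

$$\Xi=\bigcup_{i\ge1}(\Xi_i+X_i),\tag{1.1}$$

where the $X_i$ form a Poisson process of intensity $\lambda>0$ in $R^d$ and the $\Xi_i$ are independent copies of a random compact set $\Xi_0$. Writing $|\cdot|$ for Lebesgue measure, we assume throughout that $|\Xi_0|>0$ a.s. and $\mathsf E|\Xi_0|<\infty$. Nothing is lost by this: null grains do not affect volumes, and $\Xi$ has full measure if the mean is infinite. For measurability questions, see the Appendix of Heinrich (2005).

Let $(W_n)$ be a convex averaging sequence, that is, an increasing sequence of compact convex sets that exhausts $R^d$, and put

$$\hat p_n=\frac{|\Xi\cap W_n|}{|W_n|},\qquad L_n(h)=\frac1{|W_n|}\log\mathsf E\exp\{h|\Xi\cap W_n|\}.\tag{1.2}$$

Heinrich (2005) proved that $L_n$ converges to an analytic function near the origin if $|\Xi_0|$ has an exponential moment, and deduced Chernoff asymptotics for $\hat p_n$ near its mean. His bounds depend on the grain only through its volume. He left open whether $\hat p_n$ satisfies the large deviation principle. We settle this question first.

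THEOREM 1. *For every PGM, the limit $L(h)=\lim_nL_n(h)$ exists for all real $h$ and does not depend on $(W_n)$. The sequence $\hat p_n$ satisfies the large deviation principle with speed $|W_n|$ and rate function $I(x)=\sup_h(hx-L(h))$.*

For positively associated lattice fields observed in cubes, related superadditivity arguments are due to Lebowitz and Schonmann (1988).

The deeper question is whether the smoothness of $L$ persists away from the origin. For $\beta>0$, the number $L(-\beta)+\lambda$ is the pressure of the *area-interaction process* with activity $\lambda$ and inverse temperature $\beta$ [Widom and Rowlinson (1970), Baddeley and van Lieshout (1995)]. A point $h_c<0$ where the one-sided derivatives $L'_-(h_c)$ and $L'_+(h_c)$ differ is a first-order, or liquid–gas, transition. The rate function is then affine on $[L'_-(h_c),L'_+(h_c)]$.

For balls of fixed radius, such a transition was established by Ruelle (1971) and by Chayes, Chayes and Kotecký (1995), using a hidden symmetry that random grains destroy. Without symmetry, the available method is Pirogov–Sinai theory. Bricmont, Kuroda and Lebowitz (1984) applied it to mixtures. Dereudre and Renaud-Chan (2023, 2026) applied it to balls with radii in a compact subset of $(0,\infty)$ and to other saturated interactions of finite range. Dereudre and Houdebert (2019) allow unbounded radii, but in a different, multitype model. The thresholds obtained by contour methods depend on the geometry and on the dimension. Our main result shows that the transition, like Heinrich's theorem, needs information on the volume alone.

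THEOREM 2. *For every $\varepsilon\in(0,1/2)$ there is a constant $C=C(\varepsilon)$ with the following property. For every PGM in any dimension $d\ge2$ such that*

$$\mathsf P(\lambda|\Xi_0|<C)\le1/C,\tag{1.3}$$

*there is a point $h_c$ with $|h_c/\lambda+1|\le\varepsilon$, $L'_-(h_c)\le\varepsilon$ and $L'_+(h_c)\ge1-\varepsilon$. In particular, $I$ is affine on $[\varepsilon,1-\varepsilon]$.*

Every grain distribution satisfies (1.3) for all large $\lambda$. The grains may be asymmetric, disconnected or nowhere dense, and their diameters need not have any moment. For grains of constant volume, (1.3) says that $\lambda|\Xi_0|$ is at least an absolute constant. The next theorem identifies the threshold in high dimensions.

THEOREM 3. (i) *If $\lambda\mathsf E|\Xi_0|<e$, then $L$ is continuously differentiable on $(-\infty,0)$.*

(ii) *For every $v>e$ there is $d_0(v)$ such that, for every PGM with $d\ge d_0(v)$ and $\lambda|\Xi_0|=v$ a.s., $L$ is not differentiable at some $h_c<0$.*

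The closest results to (ii) concern the hard-core model on $Z^d$. There, Hadas and Peled (2026) located the onset of coexistence up to a logarithmic factor, and Keevash (2026) obtained the asymptotic value $e/(2d)$. Both use the even–odd symmetry and reflection positivity. Part (i) adapts the recursion of Weitz (2006) and Michelen and Perkins (2023); compare Chen, Liu and Yin (2023).

Theorems 2 and 3(ii) are special cases of one statement. Define

$$\kappa(y)=\mathsf E\frac{|\Xi_0\cap(\Xi_0+y)|}{|\Xi_0|^2},\qquad \alpha=\int_{R^d}\kappa(y)\min\{1,\kappa(y)/\lambda\}\,dy.\tag{1.4}$$

Thus $\kappa$ is the density of the difference of two independent uniform points of the typical grain, and $\alpha$ is small when this density is spread out. Let $\ell(\varrho)=\varrho\log\varrho-\varrho+1$. For $b>0$ and a random variable $Z$ with values in $(0,\infty]$, introduce the mean-field free energy

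$$\Phi_b(\varrho)=b\,\ell(\varrho)+1-\mathsf Ee^{-b\varrho Z},\qquad 0\le\varrho\le1,\tag{1.5}$$

with the convention $0\cdot\infty=0$.

THEOREM 4. *Consider a sequence of PGMs in which the dimension $d\ge2$, the intensity and the grain distribution may all vary. Suppose that $\alpha\to0$ and that $\lambda|\Xi_0|$ converges in distribution to $Z$, where either $0<Z<\infty$ a.s. or $Z=\infty$ a.s. Then $L(-b\lambda)/\lambda\to-\min\Phi_b$ for every $b>0$.*

*Suppose further that $\varrho_-<\varrho_+$ are minimizers of $\Phi_b$ with no minimizer between them. Then, for every $\varepsilon>0$, all but finitely many of the models have a point $h_c$ with*

$$|h_c/\lambda+b|\le\varepsilon,\qquad L'_-(h_c)\le1-\varrho_++\varepsilon,\qquad L'_+(h_c)\ge1-\varrho_--\varepsilon.\tag{1.6}$$

This also applies at moderate intensity in low dimensions. For a uniformly rotated rectangle $[0,s]\times[0,1/s]$ in the plane, $\kappa(y)\le1/(s\|y\|)$ and $\kappa$ gives mass at most $2/s$ to the unit disk. Hence $\alpha\to0$ as $s\to\infty$, and any $\lambda>e$ gives a transition once $s$ is large. Mean-field transitions have been transferred to true ones for Kac potentials by Lebowitz, Mazel and Presutti (1999), and for reflection positive lattice models by Biskup and Chayes (2003). We do not claim that $h_c$ is the only singularity of $L$.

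The proof represents $L(-\beta)$ as the value of a stochastic control problem. Sorting controls that are driven by the same noise does not increase their total cost. This is a form of the four functions theorem of Ahlswede and Daykin (1978); see Klartag and Lehec (2019) for a related use of Poisson controls. We iterate the sorting, in the spirit of the amplification circuits of Valiant (1984). If a cheap control had rare interfaces, the circuit would produce a still rather cheap control with frequent ones, contradicting local order. To make the large-scale profiles of the copies independent, we reveal a sparse sample in advance, as in Montanari (2008). Conditioning on a coarse profile and the four functions theorem also appear, combined with a Peierls argument, in Keevash (2026).

Section 2 constructs $L$ and sets up the control problem (Lemmas 1–3). Section 3 proves Theorem 4 (Lemmas 4–7), and Section 4 proves Theorems 1–3. The Appendix contains the stochastic calculus that we need and the proof of Lemma 3.

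**2. Preliminary results and a control representation.** Let $C_N=(0,N)^d$. Call a shifted grain *inner* if it lies in one of the grid cubes $C_N+Nz$, $z\in Z^d$. Let $\Xi^N$ be the union of the inner grains, and put

$$L^N(h)=N^{-d}\log\mathsf E\exp\{h|\Xi^N\cap C_N|\}.$$

Different grid cubes contribute independently to $\Xi^N$. Let $R(W)$ be the sum of $|(\Xi_i+X_i)\cap W|$ over the grains that are not inner. Then $R(W)$ is independent of $\Xi^N$, and

$$|\Xi^N\cap W|\le|\Xi\cap W|\le|\Xi^N\cap W|+R(W).\tag{2.1}$$

If $W$ is a union of grid cubes, Campbell's formula gives $\mathsf ER(W)=\varepsilon_N|W|$, where

$$\varepsilon_N=\lambda\,\mathsf E\big[\,|\Xi_0|\cdot N^{-d}|\{y\in C_N:\Xi_0+y\text{ is not inner}\}|\,\big].$$

By dominated convergence, $\varepsilon_N\to0$. The inradius of $W_n$ tends to infinity, so any fixed neighbourhood of $\partial W_n$ has volume $o(|W_n|)$. For fixed $N$ we may therefore replace $W_n$ by the union of the grid cubes that it contains.

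LEMMA 1. *For every real $h$, the limits $\lim_nL_n(h)$ and $\lim_NL^N(h)$ exist and coincide.*

PROOF. For $h\le0$, (2.1) and Jensen's inequality give

$$L^N(h)+h\varepsilon_N\le\liminf_nL_n(h)\le\limsup_nL_n(h)\le L^N(h),$$

which suffices. For $h>0$ we have $\liminf_nL_n(h)\ge L^N(h)$. It remains to show that $\liminf_NL^N(h)\ge c$ whenever $0<c<\limsup_nL_n(h)$. We use a quasi-tiling in the manner of Ornstein and Weiss (1987).

Fix $l$. Choose windows $U_1\subset\dots\subset U_l$ from the sequence, each with $L_n(h)>c$, such that the parallel set of $U_i$ at distance $\operatorname{diam}U_{i-1}$ has volume at most $(1+l^{-2})|U_i|$. A convex body $U$ lies in a box of volume at most $d!|U|$. Hence there are independent stationary packings $\mathcal P_i$ by translates of $U_i$ with volume fractions at least $1/d!$.

Delete each member of $\mathcal P_i$ that meets a member of some $\mathcal P_j$ with $j>i$. A point not covered by the remaining packing either lies in no $\mathcal P_i$, or lies in the shell between a member of some $\mathcal P_j$ and its parallel set. This has probability at most $\tau_l=(1-1/d!)^l+1/l$.

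For a tile $U$, (2.1) gives

$$\log\mathsf Ee^{h|\Xi^N\cap U|}\ge c|U|-he^{h|U_l|}\,\mathsf ER(U).$$

Apply the Harris–FKG inequality [Last and Penrose (2018), Theorem 20.4] to the tiles contained in $C_N$, and average over the packing. This yields

$$L^N(h)\ge c(1-\tau_l-o(1))-he^{h|U_l|}\varepsilon_N\qquad\text{as }N\to\infty.$$

Finally let $l\to\infty$. □

Now let $\mathbb T=R^d/NZ^d$ and $V=N^d$. Say that a set *fits* if a translate of it lies in $C_N$. For finite $B\subset\mathbb T$, put

$$H(B)=\lambda\,\mathsf E\big[\mathbf 1\{\Xi_0\text{ fits}\}\,|\{y\in\mathbb T:(\Xi_0+y)\cap B\ne\varnothing\}|\big].$$

Thus $e^{-H(B)}$ is the probability that the periodic model formed by the fitting grains misses $B$. Let $\Pi_\beta$ be a Poisson process of intensity $\beta$ on $\mathbb T$. Then $\mathsf Ee^{-H(\Pi_\beta)}$ is the Laplace transform at $\beta$ of the volume of the periodic model. This model consists of the grains inside $C_N$ and of independent further grains with mean total volume at most $\varepsilon_NV$. As in Lemma 1,

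$$F_N(\beta):=-V^{-1}\log\mathsf Ee^{-H(\Pi_\beta)}\longrightarrow-L(-\beta)\qquad\text{as }N\to\infty.\tag{2.2}$$

Until the end of Section 3 we take $1/4\le\beta\le1$; this will be arranged by scaling. The *noise* $\xi$ is a Poisson process of unit intensity on $[0,1]\times\mathbb T\times[0,\infty)$. Its atoms are written $(t,y,u)$, and $t$ is regarded as time.

A *control* consists of a *private variable* $\omega$, independent of $\xi$, and a process $r(t,y)\in[0,1]$ that is predictable for the filtration $\sigma(\omega,\xi|_{[0,t]})$. We require $r$ to depend only on atoms whose mark $u$ is below some constant. The control selects the finite set

$$B_r=\{y:(t,y,u)\in\xi,\ u\le r(t,y)\}.$$

Unless their arguments are displayed, fields are evaluated at a point $(t,x)$ that is uniform in $[0,1]\times\mathbb T$ and independent of everything else. The symbols $\mathsf E$ and $\mathsf P$ include this averaging. Put

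$$\ell_\beta(r)=\beta\,\ell(r/\beta),\qquad J_\beta(r)=\mathsf E\ell_\beta(r)+V^{-1}\mathsf EH(B_r).$$

By the variational formula recalled in the Appendix,

$$F_N(\beta)=\min_rJ_\beta(r).\tag{2.3}$$

We call $\Delta(r)=\Delta_\beta(r)=J_\beta(r)-F_N(\beta)\ge0$ the *excess* of $r$. Note that

$$J_{\beta'}(r)=J_\beta(r)+\beta'-\beta-\log(\beta'/\beta)\,\mathsf Er.\tag{2.4}$$

Controls can be mixed by adding a coin to the private variable, and all expectations are affine under mixing. By *copies* of a control we mean controls obtained from independent copies of $\omega$ and the **same** noise.

LEMMA 2. *Let $r^{(1)}\ge\dots\ge r^{(m)}$ be the pointwise order statistics of $m$ copies of a control $r$. Then $\sum_j\Delta(r^{(j)})\le m\Delta(r)$.*

PROOF. Sorting does not change the sum of the terms $\ell_\beta$. The set $B_{r^{(j)}}$ consists of the points selected by at least $j$ copies. If it meets a set $K$, then at least $j$ copies select a point of $K$. Hence sorting does not increase the number of selected sets that meet $K$. Integrating over $K=\Xi_0+y$ shows that it does not increase the sum of the terms $H$. □

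A *kernel* is a square integrable probability density $k$ on $R^d$ with bounded support. We always take $N$ so large that the support fits. Given a Lipschitz function $\chi:[0,1]\to[0,1]$, put

$$S_r(y)=\int_0^1\chi(r(t,y))\,dt.$$

Translating a control by a private uniform vector changes none of the averages considered here. We may therefore assume that the field $r$ is stationary. The next lemma says that the coarse profile $k*S_r$ can be made private at little cost.

LEMMA 3. *Let $r$ be a stationary control, $k$ a kernel and $V^{-1}\le\theta<1$. Put*

$$\eta=(1+2\operatorname{Lip}\chi)\sqrt\theta+\|k\|_2/\sqrt\theta.\tag{2.5}$$

*On an extension of the probability space there are a control $\tilde r$, driven by a noise of its own, and a stationary field $f:\mathbb T\to[0,1]$ that depends only on the private variable of $\tilde r$, such that*

$$\Delta(\tilde r)\le\Delta(r)+2\theta,\quad \mathsf E|\tilde r-r|\le2\sqrt\theta,\quad \mathsf E|f-k*S_r|\le\eta,\quad \mathsf E|f-k*S_{\tilde r}|\le\eta.$$

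**3. Propagation of local order and proof of Theorem 4.** Fix the absolute constants

$$m=192^2,\qquad c_0=\frac1{20m^2},\qquad c_1=\frac12\Big(\frac{c_0}2\Big)^m,\qquad\vartheta=\frac{c_0c_1}{288m}.$$

For $1\le j\le m$, *gate $j$* maps $m$ bits to $1$ if at least $j$ of them equal $1$, and to $0$ otherwise. An input is *pivotal* if exactly $j-1$ of the other inputs equal $1$. For independent inputs with mean $q$, the expected number of pivotal inputs is

$$g(j,q)=m\binom{m-1}{j-1}q^{j-1}(1-q)^{m-j}\le m.$$

LEMMA 4. *Let $(s_0,a_0,b_0)$ be a random triple of bits. Obtain $(s_{i+1},a_{i+1},b_{i+1})$ by applying gate $j_i$ coordinatewise to $m$ independent copies of $(s_i,a_i,b_i)$. Suppose that $g_i:=g(j_i,\mathsf Es_i)\ge16$, and put $G_n=g_0\cdots g_{n-1}$, $G_0=1$. If $G_n\mathsf P(a_0\ne s_0)\le c_0$, then*

$$\mathsf P(a_n\ne b_n)\ge c_1\min\{1,\;G_n\mathsf P(a_0\ne b_0)\}.$$

PROOF. Let $\pi_i=\mathsf P(a_i\ne s_i)$ and $\psi_i=\mathsf P(a_i\ne b_i)$. If $a_{i+1}\ne s_{i+1}$, then either two inputs have $a\ne s$, or just one does and it is pivotal for the $s$-coordinates. Thus $\pi_{i+1}\le g_i\pi_i(1+m^2\pi_i)$. Since $\exp(3m^2c_0)<2$, induction gives

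$$\pi_i\le2G_i\pi_0\quad(i\le n),\qquad\sum_{i\le n}\pi_i\le3c_0.$$

We have $a_{i+1}\ne b_{i+1}$ if one input has $a\ne b$ and is pivotal for the $s$-coordinates, while all others have $a=b=s$. The same holds if all inputs have the same pair $(a,b)$ with $a\ne b$. Hence

$$\psi_{i+1}\ge g_i\psi_i\big(1-m^2(\pi_i+\psi_i)\big),\qquad\psi_{i+1}\ge(\psi_i/2)^m.$$

We may assume $\psi_n\le c_0$. Let $i_0$ be the least index such that $\psi_i\le c_0$ for all $i_0\le i\le n$. In this range $\psi_i$ at least doubles at each step, so these $\psi_i$ sum to at most $2c_0$. Consequently,

$$\psi_n\ge(1-5m^2c_0)\,\psi_{i_0}G_n/G_{i_0}=\tfrac34\,\psi_{i_0}G_n/G_{i_0}.$$

Either $i_0=0$ or $\psi_{i_0}\ge(c_0/2)^m$, and the assertion follows in both cases. □

For Lemmas 5 and 6, fix $0\le r_-<r_+\le1$ and let $\chi$ be the distribution function of the uniform law on $[r_-,r_+]$. Define the local *minority fraction* and the local *phase* of a control by

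$$Y_{k,r}=\min\{k*S_r,\,1-k*S_r\},\qquad\Lambda_{k,r}=\mathbf 1\{k*S_r\ge1/2\}.$$

Write $\check k(y)=k(-y)$. The following lemma is the central step.

LEMMA 5. *There are absolute constants $c_*,C_*>0$ with the following property. Let $k,\theta,\eta$ be as in Lemma 3 and let $G\ge16$. Suppose that*

$$\mathsf EY_{k,r}\le\gamma\quad\text{and}\quad\mathsf P(Y_{k,r}>\vartheta)\le\delta\qquad\text{whenever }\Delta(r)\le3(mG)^{5/4}\theta,\tag{3.1}$$

*where $\gamma+\delta\log G+G\eta\le c_*$. Then there is a probability density $k'\le2k*\check k$ such that every control with $\Delta(r)\le\theta$ satisfies*

$$\mathsf P(Y_{k,r}>\vartheta/2)\le\frac{C_*}G,\qquad\int\mathsf P\big(\Lambda_{k,r}(x)\ne\Lambda_{k,r}(x-w)\big)\,k'(w)\,dw\le\frac{C_*}G.\tag{3.2}$$

PROOF. Let $\Delta(r)\le\theta$, and take $r_0=\tilde r$ and $f$ from Lemma 3. From now on $\xi$ denotes the noise of $r_0$. Define the *label* $s(y)=\mathbf 1\{f(y)\ge1/2\}$, and let $\mathcal G=\sigma(\xi,x)$. Since $f$ is stationary and private, $f(x)$ and $s(x)$ are independent of $\mathcal G$.

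*Step 1: the circuit.* Put $q_0=\mathsf Es(x)$. Suppose that a control $r_i$ and a number $q_i$ have been constructed. The numbers $g(j,q_i)/m$ form a binomial distribution with variance at most $m/4$. By Chebyshev's inequality, some set of at most $3\sqrt m$ indices carries mass at least $3/4$. Hence the indices with $g(j,q_i)\ge\sqrt m/12=16$ carry mass at least $1/2$.

By Lemma 2, one of these indices, $j_i$, satisfies $\Delta(r_i^{(j_i)})\le2g_i\Delta(r_i)$, where $g_i=g(j_i,q_i)$. Let $r_{i+1}=r_i^{(j_i)}$, and let $q_{i+1}$ be the mean output of gate $j_i$ on independent inputs with mean $q_i$.

Stop at the first $n$ with $G_n\ge G$. Then $G_n\le mG$ and $n\le\log G$. Since $2g_i\le g_i^{5/4}$ and $\Delta(r_0)\le3\theta$, the bounds (3.1) apply to $Y_i:=Y_{k,r_i}(x)$ for all $i\le n$.

Let $\mathsf Q$ be the law of a test point $z=(t,\zeta,u)$ with independent coordinates, where $t$ is uniform on $[0,1]$, $\zeta$ has density $k$ and $u$ is uniform on $[r_-,r_+]$. The bits $\sigma_i(z)=\mathbf 1\{r_i(t,x-\zeta)\ge u\}$ have $\mathsf Q$-average $k*S_{r_i}(x)$. Put

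$$\pi(z)=\mathsf P(\sigma_0(z)\ne s(x)\mid\mathcal G),\qquad\psi_i(z,z')=\mathsf P(\sigma_i(z)\ne\sigma_i(z')\mid\mathcal G),$$

and $A_i=\{z:G_i\pi(z)\le c_0\}$. Since $2S(1-S)\le2\min\{S,1-S\}$ on $[0,1]$,

$$\iint\psi_i\,d\mathsf Q\,d\mathsf Q\le2\,\mathsf E(Y_i\mid\mathcal G).\tag{3.3}$$

Given $\mathcal G$, copies are independent, and taking the $j$th order statistic acts on the bits as gate $j$. Lemma 4 therefore applies conditionally to $(s(x),\sigma_0(z),\sigma_0(z'))$ and gives

$$\psi_i(z,z')\ge c_1\min\{1,G_i\psi_0(z,z')\}\qquad\text{for }z\in A_i.\tag{3.4}$$

*Step 2: $A_n$ is usually large.* We claim that

$$\mathsf P\big(\mathsf Q(A_n)<5/6\big)\le\frac{6(\gamma+2\eta)}{c_0}+\frac{12mG\eta}{c_0}+\frac{n\delta}\vartheta.\tag{3.5}$$

We have $\mathsf E\int\pi\,d\mathsf Q=\mathsf E|k*S_{r_0}-s|\le\gamma+2\eta$. So the first term bounds the probability that $\mathsf Q(A_0)<5/6$. Let $E$ be the event $|k*S_{r_0}(x)-f(x)|>1/6$. As $\mathsf P(E)\le6\eta$, the second term bounds the probability that $\mathsf P(E\mid\mathcal G)>c_0/(2G_n)$.

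Fix a value of $(\xi,x)$ outside these two cases for which $\mathsf Q(A_n)<5/6$. There is $i<n$ with $\mathsf Q(A_i)\ge5/6>\mathsf Q(A_{i+1})$. Let $z'\notin A_{i+1}$. The event $\{\sigma_0(z')\ne s(x)\}\setminus E$ has conditional probability at least $c_0/(2G_{i+1})$. On this event, the set of $z$ with $\sigma_0(z)=s(x)$ has $\mathsf Q$-measure at least $1/3$, so its intersection with $A_i$ has measure at least $1/6$.

Let $w(z)$ be the probability that $\sigma_0(z)=s(x)$, given this event and $\mathcal G$. Then

$$\int_{A_i}w\,d\mathsf Q\ge\frac16,\qquad G_i\psi_0(z,z')\ge\frac{c_0}{2m}\,w(z).$$

Integrate (3.4) over $z\in A_i$ and $z'\notin A_{i+1}$, and use (3.3). This gives

$$2\,\mathsf E(Y_i\mid\mathcal G)\ge\frac{c_0c_1}{72m}=4\vartheta,$$

and hence $\mathsf P(Y_i>\vartheta\mid\mathcal G)\ge\vartheta$. By (3.1), for each $i$ this happens with probability at most $\delta/\vartheta$. This proves (3.5).

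*Step 3: the label determines most bits.* If $z\in A_n$ and $\pi(z')>2/G$, then $\psi_0(z,z')\ge\pi(z')-\pi(z)\ge1/G_n$, so $\psi_n(z,z')\ge c_1$ by (3.4). On the event $\mathsf Q(A_n)\ge5/6$, (3.3) therefore gives $\mathsf Q(\pi>2/G)\le3\mathsf E(Y_n\mid\mathcal G)/c_1$. Together with (3.1) and (3.5), this shows that

$$\mathsf E\,\mathsf Q(\pi>2/G)\le\vartheta/16,\tag{3.6}$$

provided that $c_*\le1$ is small enough.

*Step 4: large minority fractions are rare.* By (3.6), the $\mathcal G$-measurable event $\mathsf Q(\pi>2/G)\le\vartheta/8$ has probability at least $1/2$. On it,

$$Y_0\le\vartheta/8+\mathsf Q\{z:\pi(z)\le2/G,\ \sigma_0(z)\ne s(x)\},$$

and the last term has conditional mean at most $2/G$. So $\mathsf P(Y_0>\vartheta/4\mid\mathcal G)\le16/(\vartheta G)$ there.

The event $U=\{\min(f(x),1-f(x))>3\vartheta/8\}$ is independent of $\mathcal G$. Therefore

$$\tfrac12\mathsf P(U)\le16/(\vartheta G)+8\eta/\vartheta.$$

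If $U$ fails and $|f(x)-k*S_r(x)|\le\vartheta/8$, then $Y_{k,r}(x)\le\vartheta/2$ and $\Lambda_{k,r}(x)=s(x)$. Since $\eta\le1/G$,

$$\mathsf P\big(Y_{k,r}>\vartheta/2\ \text{ or }\ \Lambda_{k,r}\ne s\big)\le56/(\vartheta G).\tag{3.7}$$

*Step 5: changes of phase are rare.* Let $y$ be uniform on $\mathbb T$, and let $\zeta,\zeta'$ be independent with density $k$. Apply (3.6) with $x=y+\zeta$ and with $x=y+\zeta'$. With probability at least $1/2$ over $(\xi,y,t,u,\zeta,\zeta')$, each of the labels $s(y+\zeta)$ and $s(y+\zeta')$ differs from the single bit $\mathbf 1\{r_0(t,y)\ge u\}$ with conditional probability at most $2/G$.

The two labels then differ with conditional probability at most $4/G$. Since $s$ is stationary and private, that probability depends only on $\zeta-\zeta'$. In view of (3.7), the function

$$D_r(w)=\mathsf P\big(\Lambda_{k,r}(x)\ne\Lambda_{k,r}(x-w)\big)$$

is at most $C_*/G$ on a set of $(k*\check k)$-measure at least $1/2$, where $C_*=4+112/\vartheta$.

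Thus, for each $r$ with $\Delta(r)\le\theta$, some probability density $k'\le2k*\check k$ has $\int D_rk'\le C_*/G$. These densities form a weakly compact convex subset of $L^2$. By mixing, the functions $D_r$ form a convex set. The minimax theorem [Fan (1953)] now provides one $k'$ that serves for all $r$. □

Iteration gives a criterion for a first-order transition.

LEMMA 6. *For every $\varepsilon\in(0,1/20]$ there is $\gamma_*>0$, depending only on $\varepsilon$ and $r_+-r_-$, such that the following holds for every PGM with $d\ge2$. Let $0<\bar\theta\le1$, let $k$ be a kernel with $\|k\|_2^2\le\gamma_*\bar\theta$, and let $1/4<\beta_1<\beta_2<1$. Suppose that, for all large $N$:*

(a) *$\mathsf EY_{k,r}\le\gamma_*$ whenever $\beta\in[\beta_1,\beta_2]$ and $\Delta_\beta(r)\le\bar\theta$;*

(b) *optimal controls have $\mathsf ES_r\le1/2$ at $\beta_1$ and $\mathsf ES_r\ge1/2$ at $\beta_2$.*

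*Then there is $\beta_c\in[\beta_1,\beta_2]$ with*

$$L'_-(-\beta_c)\le1-\frac{r_+-3\varepsilon}{\beta_c},\qquad L'_+(-\beta_c)\ge1-\frac{r_-+3\varepsilon}{\beta_c}.\tag{3.8}$$

PROOF. *Step 1: order on all scales.* Let $\gamma=\min\{\varepsilon^2,c_*/2\}$, and let $a_0$ be a large integer depending only on $\gamma$ and $r_+-r_-$. For $a\ge a_0$, put

$$\theta_a=\bar\theta\,(a!)^{-16},\qquad\gamma_a=\frac\gamma2+2C_*\sum_{a_0<i\le a}i^{-2}\le\gamma.$$

We claim that, for each $a$, all large $N$ and each $\beta\in[\beta_1,\beta_2]$, there is a kernel $k_a$ with $\|k_a\|_2^2\le\bar\theta(a!)^{-19}$ such that

$$\mathsf EY_{k_a,r}\le\gamma_a\quad\text{and}\quad\mathsf P(Y_{k_a,r}>\vartheta)\le1/a\qquad\text{whenever }\Delta_\beta(r)\le\theta_a.\tag{3.9}$$

The kernel may depend on $N$ and $\beta$, but its support will lie in a ball that does not. For $a=a_0$, take $k_a=k$ and $\gamma_*=\min\{\gamma/2,\vartheta/a_0,(a_0!)^{-19}\}$.

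To pass from $a-1$ to $a$, apply Lemma 5 with the kernel $k_{a-1}$, $\theta=\theta_a$, $G=a^{12}$ and $\delta=1/(a-1)$. Its hypotheses hold if $a_0$ is large, because $3m^{5/4}a^{15}\theta_a\le\theta_{a-1}$ and

$$\eta\le(1+2\operatorname{Lip}\chi)(a!)^{-8}+a^8((a-1)!)^{-3/2}.$$

Let $T=a^{10}$, and let $k_a$ be the density of $\zeta+Tw$, where $\zeta$ and $w$ are independent with densities $k_{a-1}$ and $k'$. Then

$$\|k_a\|_2^2\le T^{-d}\|k'\|_2^2\le4T^{-d}\|k_{a-1}\|_2^2\le a^{-19}\|k_{a-1}\|_2^2.$$

This is the only place where $d\ge2$ is used.

Let $\Delta_\beta(r)\le\theta_a$, and write $Y$ and $\Lambda$ for its minority fraction and phase with respect to $k_{a-1}$. Let $D(x)$ be the probability, over $w$ alone, that $Y(x-Tw)>\vartheta/2$ or $\Lambda(x-Tw)\ne\Lambda(x)$. Splitting $Tw$ into $T$ equal steps, we obtain from (3.2) that

$$\mathsf ED\le(T+1)C_*/G\le2C_*a^{-2}.$$

Moreover,

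$$Y_{k_a,r}(x)\le|k_a*S_r(x)-\Lambda(x)|\le\int\min\{Y(x-Tw),\vartheta/2\}\,k'(w)\,dw+D(x).$$

Hence $\mathsf EY_{k_a,r}\le\gamma_a$, and $\mathsf P(Y_{k_a,r}>\vartheta)\le\mathsf P(D>\vartheta/2)\le1/a$. This proves (3.9).

*Step 2: two phases.* By (2.4), $\Delta_\beta(r)$ is Lipschitz in $\beta$, uniformly in $r$. Choose optimal controls along a fine grid in $[\beta_1,\beta_2]$. By (b), two neighbouring ones have $\mathsf ES_r$ on opposite sides of $1/2$. Mixing them gives a value $\beta_N$ and a control $r$ with $\Delta_{\beta_N}(r)\le1/N$ and $\mathsf ES_r=1/2$. Pass to a subsequence along which $\beta_N\to\beta_c$.

Fix $l$ with $(3/4)^l\le\varepsilon$. Apply Lemma 3 to $r$ with $k_a$ and $\theta_a$. Here $a$ is so large that $\eta\le\min\{\varepsilon^2,\varepsilon/l\}$, and $N$ is large in terms of $a$. By (3.9),

$$|\mathsf Ef-1/2|\le\varepsilon^2,\qquad\mathsf E\min\{f,1-f\}\le2\varepsilon^2.$$

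Hence each of the events $f\ge1-\varepsilon$ and $f\le\varepsilon$ has probability at least $1/4$.

Let $r^{\max}$ and $r^{\min}$ be the maximum and the minimum of $l$ copies of $\tilde r$. By Lemma 2, both have excess at most $3l\theta_a$. The profiles $f_1(x),\dots,f_l(x)$ of the copies are independent, so

$$\mathsf ES_{r^{\max}}\ge\mathsf E\max_if_i-l\eta\ge1-3\varepsilon,\qquad\mathsf ES_{r^{\min}}\le\mathsf E\min_if_i+l\eta\le3\varepsilon.$$

Since $r_+\chi(r)\le r\le r_-+\chi(r)$ on $[0,1]$, it follows that $\mathsf Er^{\max}\ge r_+-3\varepsilon$ and $\mathsf Er^{\min}\le r_-+3\varepsilon$.

Insert these two controls in (2.3) and (2.4). Let $N\to\infty$ and then $a\to\infty$. By (2.2), for $\beta\in[1/4,1]$ with $\pm(\beta-\beta_c)>0$,

$$L(-\beta_c)-L(-\beta)\le\beta-\beta_c-(r_\pm\mp3\varepsilon)\log(\beta/\beta_c).$$

Letting $\beta\to\beta_c$ from either side gives (3.8). □

It remains to verify (a) and (b). Consider the sequence of Theorem 4 and index it by $\nu$. A dilation of space leaves $\alpha$, $\lambda|\Xi_0|$ and the function $b\mapsto L(-b\lambda)/\lambda$ unchanged. We may therefore give all the models the same intensity $\lambda$, of our choice. Put

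$$\Psi_\beta(r)=\ell_\beta(r)+\lambda\,\mathsf E(1-e^{-rZ/\lambda}),\qquad0\le r\le1.$$

This function is lower semicontinuous, and $\Psi_\beta(\beta\varrho)=\lambda\Phi_{\beta/\lambda}(\varrho)$. Its set of minimizers $\mathcal M_\beta$ is a closed subset of $[0,\beta]$.

The set $\{\kappa>\lambda\}$ has $\kappa$-measure at most $\alpha$. Restrict $\kappa$ to the part of $\{\kappa\le\lambda\}$ in a large ball, and normalize. For large $\nu$ this gives kernels $k_\nu$ with

$$\|k_\nu-\kappa\|_1\le4\alpha\to0,\qquad\|k_\nu\|_2^2\le\lambda\alpha/(1-2\alpha)^2\to0.$$

Choose $N_\nu$ such that, for $N\ge N_\nu$, the support of $k_\nu$ fits, $V\|k_\nu\|_2\ge1$, and $\Xi_0$ fits with probability at least $1-1/\nu$.

LEMMA 7. *Let $\beta_\nu\to\beta$. For each $\nu$, let $r=r_\nu$ be a control on a torus of side $N\ge N_\nu$, and suppose that $\Delta_{\beta_\nu}(r)\to0$. Then $F_N(\beta_\nu)\to\min\Psi_\beta$, and*

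$$\mathsf E\operatorname{dist}(r,\mathcal M_\beta)\to0,\qquad\mathsf E|r(t,x)-r(t',x-\zeta)|\to0,\tag{3.10}$$

*where $t'$ is an independent uniform time and $\zeta$ is independent with density $k_\nu$.*

PROOF. Constant controls show that $\limsup F_N(\beta_\nu)\le\min\Psi_\beta$.

For the converse, apply Lemma 3 with $\chi$ the identity and $\theta=\|k_\nu\|_2$, so that $\eta\to0$. We may replace $r$ by $\tilde r$. Put $\bar r(y)=\int_0^1r(t,y)\,dt$ and $D(y)=\bar r(y)-\mathsf E(\bar r(y)\mid\omega)$. Since $f$ is private, $\mathsf E|k_\nu*D|\le2\eta$. Let $\langle\cdot\rangle$ denote the average of a periodic function over $\Xi_0+x$, with $\Xi_0$ independent of everything else. Then

$$\mathsf E\langle D\rangle^2=\mathsf E[D\cdot(\kappa*D)]\le2\eta+4\alpha\to0.\tag{3.11}$$

Fix $M<\infty$ and let $w=\min\{|\Xi_0|,M\}$. Let $\mathsf E'$ denote expectation given $\omega$, $x$ and a fitting grain $\Xi_0$. Let $A$ be the event that $B_r$ misses $\Xi_0+x$. By (A.2), $\mathsf E'[\mathbf 1_Ae^{w\langle\bar r\rangle}]\le1$. Use the inequality $1\le e^s+|s|$ with $s=w\langle D\rangle$, and then Jensen's inequality, to get

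$$\mathsf E'\mathbf 1_A\le e^{-w\mathsf E'\langle\bar r\rangle}+M\mathsf E'|\langle D\rangle|\le\mathsf E'e^{-w\langle\bar r\rangle}+M\mathsf E'|\langle D\rangle|.$$

Since $\ell_\beta''\ge1$ on $(0,1]$, this and (3.11) give

$$J_{\beta_\nu}(r)\ge\tfrac12\mathsf E(r-\bar r)^2+\mathsf E\ell_\beta(\bar r)+\lambda\,\mathsf E(1-e^{-w\langle\bar r\rangle})-o(1).\tag{3.12}$$

Let $\mu_\nu$ be the distribution of the values of $\bar r$ on $\Xi_0+x$. This is a random probability measure on $[0,1]$. As $x$ is uniform, its conditional mean given $\Xi_0$ does not depend on $\Xi_0$. By compactness, it suffices to argue along a subsequence on which $(\lambda|\Xi_0|,\mu_\nu)$ converges in distribution to a pair $(Z,\mu)$. The conditional mean of $\mu$ given $Z$ then does not depend on $Z$.

Let $\bar\mu$ be the barycentre of $\mu$. Letting $\nu\to\infty$ and then $M\to\infty$ in (3.12), we find

$$\begin{aligned}\liminf\big[J_{\beta_\nu}(r)-\tfrac12\mathsf E(r-\bar r)^2\big]&\ge\mathsf E\int\ell_\beta\,d\mu+\lambda\,\mathsf E(1-e^{-\bar\mu Z/\lambda})\\&\ge\mathsf E\int\Psi_\beta\,d\mu\ \ge\ \min\Psi_\beta.\end{aligned}$$

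The second inequality is Jensen's, for the concave function $a\mapsto1-e^{-aZ/\lambda}$.

By the upper bound at the start of the proof, equality holds throughout. Hence $F_N(\beta_\nu)\to\min\Psi_\beta$, $\mathsf E(r-\bar r)^2\to0$, and $\mu$ is a.s. carried by $\mathcal M_\beta$. If $0<Z<\infty$, equality in Jensen's inequality forces $\mu$ to be a point mass. If $Z=\infty$, it forces $\mu(\{0\})\in\{0,1\}$. In that case $\mathcal M_\beta\subset\{0,\beta\}$, so $\mu$ is again a point mass. These facts and $\|k_\nu-\kappa\|_1\to0$ give (3.10). □

PROOF OF THEOREM 4. Scale the models so that $b\lambda=1/2$. The convergence of $L(-b\lambda)/\lambda$ follows from (2.2) and Lemma 7.

Put $r_\pm=\varrho_\pm/2$, fix $\varepsilon\le1/20$ and take $\gamma_*$ from Lemma 6. The function $\chi$ of that lemma is Lipschitz and takes only the values $0$ and $1$ on $\mathcal M_{1/2}$. So (3.10) with $\beta=1/2$ implies $\mathsf EY_{k_\nu,r}\to0$. Consequently there are $\bar\theta\in(0,1]$ and $\tau\in(0,\varepsilon]$ such that (a) holds on $[1/2-\tau,1/2+\tau]$ for all large $\nu$ and all $N\ge N_\nu$. Otherwise we could select a sequence contradicting Lemma 7.

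The function $\Psi_\beta(r)$ differs from $\Psi_{1/2}(r)-r\log(2\beta)$ by a constant. Hence

$$\mathcal M_{1/2-\tau}\subset[0,r_-],\qquad\mathcal M_{1/2+\tau}\subset[r_+,1],$$

and Lemma 7 gives (b) for large $\nu$. Finally, $\|k_\nu\|_2^2\le\gamma_*\bar\theta$ for large $\nu$. Lemma 6 yields (3.8) with $|\beta_c-1/2|\le\varepsilon$. Since $\varepsilon$ is arbitrary, (1.6) follows. □

**4. Proofs of Theorems 1–3.**

PROOF OF THEOREM 1. Lemma 1 gives the existence of $L$. The large deviation upper bound follows from the exponential Chebyshev inequality [Dembo and Zeitouni (1998), Theorem 2.3.6(a)].

For the lower bound, fix $x$ with $I(x)<\infty$ and $\varepsilon>0$. If $\varepsilon_N\le\varepsilon/2$, then $\mathsf P(R(W)\le\varepsilon|W|)\ge1/2$ for every union $W$ of grid cubes. By (2.1), independence and Cramér's theorem for the contributions of the cubes,

$$\begin{aligned}\liminf_n\frac{\log\mathsf P(|\hat p_n-x|<4\varepsilon)}{|W_n|}&\ge-\inf_{|y-x|\le\varepsilon}\,\sup_h\,(hy-L^N(h))\\&=-\sup_h\,(hx-\varepsilon|h|-L^N(h)).\end{aligned}$$

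As $N\to\infty$, the concave functions in the last supremum converge locally uniformly to a function bounded above by $I(x)-\varepsilon|h|$. Their suprema therefore converge to a number not exceeding $I(x)$. □

PROOF OF THEOREM 2. For $c>0$, write $\kappa=\kappa_1+\kappa_2$, where $\kappa_1$ is the contribution of the grains with $\lambda|\Xi_0|\ge c$. Then $\kappa\min\{1,\kappa/\lambda\}\le4\kappa_1^2/\lambda+2\kappa_2$. The sharp Young inequality of Beckner (1975) gives

$$\|\mathbf 1_K*\mathbf 1_{-K}\|_2^2\le(16/27)^{d/2}|K|^3.$$

Hence

$$\alpha\le\frac4c\Big(\frac{16}{27}\Big)^{d/2}+2\,\mathsf P(\lambda|\Xi_0|<c).\tag{4.1}$$

If the theorem failed for some $\varepsilon$, there would be counterexamples satisfying (1.3) with $C\to\infty$. Along this sequence $Z=\infty$, and $\alpha\to0$ by (4.1). The function $\Phi_1(\varrho)=\ell(\varrho)+\mathbf 1\{\varrho>0\}$ has exactly the minimizers $0$ and $1$. This contradicts Theorem 4. The statement on $I$ follows by Legendre duality. □

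PROOF OF THEOREM 3. (i) Put $v=\lambda\mathsf E|\Xi_0|$. Let $\mu_0$ be the finite intensity measure of the shifted grains contained in $C_N$. For $\beta>0$, a measure $\mu\le\mu_0$ and a measurable function $w:C_N\to[0,1]$, define

$$\mathcal Z(\mu,w)=\sum_{n\ge0}\frac1{n!}\int\exp\Big\{\beta\int_{C_N\setminus(K_1\cup\dots\cup K_n)}w(y)\,dy\Big\}\,\mu(dK_1)\cdots\mu(dK_n),$$

$$\varrho_{\mu,w}(y)=\frac{\mathcal Z(\mathbf 1_{\{K\not\ni y\}}\mu,\,w)}{\mathcal Z(\mu,w)},\qquad a_{\mu,w}(K)=\frac{\mathcal Z(\mu,\,\mathbf 1_{K^c}w)}{\mathcal Z(\mu,w)}.$$

Let $\mu_s$ be $\mu$ multiplied by $s$ on $\{K\ni y\}$, and let $w_s$ be $w$ multiplied by $s$ on $K$. Differentiating $\log\mathcal Z$ with respect to $s$ gives

$$-\log\varrho_{\mu,w}(y)=\int_0^1\!\!\int_{K\ni y}a_{\mu_s,w}(K)\,\mu(dK)\,ds,\qquad-\log a_{\mu,w}(K)=\beta\int_0^1\!\!\int_K\varrho_{\mu,w_s}(y)\,w(y)\,dy\,ds.$$

Let $A$ be the supremum of $|\beta\,\partial_\beta\log\varrho_{\mu,w}(y)|$ over $\mu$, $w$ and $y$. It is at most $\beta N^d$. The second identity yields

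$$|\beta\,\partial_\beta a|\le(1+A)\,a|\log a|\le(1+A)/e.$$

Since $\mu\{K\ni y\}\le v$, the first identity then gives $A\le(1+A)v/e$, that is, $A\le v/(e-v)$.

Finally, $(L^N)'(-\beta)=1-N^{-d}\int\varrho(y)\,dy$, with $\varrho$ taken at the full intensity measure and $w\equiv1$. Hence

$$0\le(L^N)''(-\beta)\le\frac v{(e-v)\beta}.$$

By Lemma 1, $L$ has a locally Lipschitz derivative on $(-\infty,0)$.

(ii) If the assertion failed, there would be counterexamples with $d\to\infty$. Along this sequence $Z=v$, and $\alpha\to0$ by (4.1). By Theorem 4, it suffices to show that $\Phi_1$ has exactly two minimizers.

All minimizers lie in $(0,1)$. The second derivative $\Phi_1''(\varrho)=(1-v^2\varrho e^{-v\varrho})/\varrho$ has at most two zeros, so there are at most two minimizers. Moreover,

$$\Phi_1(\varrho)=\min_{\varrho'}\big[\ell(\varrho)+\ell(\varrho')+v\varrho\varrho'\big],$$

with the minimum attained at $\varrho'=e^{-v\varrho}$. By symmetry, $e^{-v\varrho}$ minimizes $\Phi_1$ whenever $\varrho$ does. A unique minimizer would therefore satisfy $\varrho=e^{-v\varrho}$. For $v>e$ this implies $v\varrho>1$, and then $\Phi_1''(\varrho)<0$, which is impossible. □

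## APPENDIX

We use the following three facts from the stochastic calculus of Poisson processes.

1. For bounded measurable $H$, Theorem 2.1 of Budhiraja, Dupuis and Maroulas (2011) states that
$$-\log\mathsf Ee^{-H(\Pi_\beta)}=\inf_r\mathsf E\Big[\int_0^1\!\!\int_{\mathbb T}\ell_\beta(r(t,y))\,dy\,dt+H(B_r)\Big],\tag{A.1}$$
where the infimum is over nonnegative predictable processes. Conditioning on $\omega$ shows that private variables do not lower it.

2. For a control $r$ and a Borel set $K\subset\mathbb T$, the stochastic exponential gives
$$\mathsf E\Big[\mathbf 1\{B_r\cap K=\varnothing\}\exp\Big\{\int_0^1\!\!\int_Kr(t,y)\,dy\,dt\Big\}\,\Big|\,\omega\Big]=1.\tag{A.2}$$

3. Let $\Pi$ be a Poisson process with finite intensity measure $dt\,\mu(dz)$, $0\le t\le1$. Let $\phi(\Pi)$ be a probability density that is bounded above and away from zero, and put $\phi_t(\cdot)=\mathsf E\phi(\cdot+\Pi|_{(t,1]})$. Under the tilted law, $\Pi$ has compensator $\rho\,dt\,\mu(dz)$, where
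$$\rho(t,z)=\frac{\phi_t(\Pi|_{[0,t)}+\delta_{(t,z)})}{\phi_t(\Pi|_{[0,t)})},\qquad\mathsf E[\phi\log\phi]=\mathsf E\Big[\phi\iint\ell(\rho)\,d\mu\,dt\Big].\tag{A.3}$$
This is the Clark–Ocone formula combined with Girsanov's theorem; see Zhang (2009).

The minimum in (2.3) is attained within our class of controls. Indeed, apply (A.3) to a process of intensity $\beta$ on $[0,1]\times\mathbb T$, with $\phi$ proportional to $e^{-H}$. Since $H$ is increasing, $\rho\le1$. Selecting the atoms of $\xi$ successively with $r=\beta\rho$ defines a control for which $B_r$ has the tilted law. By (A.3), $J_\beta(r)=F_N(\beta)$.

PROOF OF LEMMA 3. Let $n=\lceil\theta V\rceil\le2\theta V$. Add independent uniform points $(t_i,y_i)\in[0,1]\times\mathbb T$, $i\le n$, to the private variable $\omega$. Given $(\omega,\xi)$, generate $O\in\{0,1\}^n$ as follows. With probability $1-\theta$, its coordinates are independent with means $\chi(r(t_i,y_i))$. With probability $\theta$, it is uniform. Put

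$$f(y)=\min\Big\{1,\ \frac Vn\sum_{i\le n}O_i\,k(y-y_i)\Big\}.$$

This field is stationary. In the first alternative, given the field $r$, the normalized sum has mean $k*S_r(y)$ and variance at most $\|k\|_2^2/\theta$. Hence

$$\mathsf E|f-k*S_r|\le\theta+\|k\|_2/\sqrt\theta.\tag{A.4}$$

We now make $O$ private. Suppose that $r$ uses only atoms with $u\le M$, where $M\ge1$. Given $\omega$ and $O=o$, the law of these atoms has the density

$$\phi^o=\mathsf P(O=o\mid\omega,\xi)/\mathsf P(O=o\mid\omega),$$

which lies between $\theta2^{-n}$ and $2^n/\theta$. By (A.3), in the filtration $\sigma(\omega,O,\xi|_{[0,t]})$ the noise has an intensity $\rho(t,y,u)$ that is bounded above and away from zero, and equals $1$ for $u>M$. Moreover,

$$\mathsf E\int_0^\infty\ell(\rho(t,x,u))\,du=V^{-1}\mathsf E\log\phi^O\le V^{-1}n\log2\le2\theta.\tag{A.5}$$

Since $\sum_o\mathsf P(O=o\mid\omega)\,\phi^o\equiv1$, the formula for $\rho$ also gives

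$$\mathsf E\big(\rho(t,y,u)\mid\omega,\xi|_{[0,t)}\big)=1.\tag{A.6}$$

Let $\Theta(t,y,u)=\int_0^u\rho(t,y,u')\,du'$. Obtain $\tilde\xi$ from $\xi$ by replacing each mark $u$ with $\Theta(t,y,u)$. The compensator of $\tilde\xi$ in the enlarged filtration is Lebesgue measure. So $\tilde\xi$ is a unit Poisson process independent of $(\omega,O)$ [Jacod and Shiryaev (2003), Theorem II.4.8].

The atoms of $\xi$ with $u\le M$ can be recovered one by one, in order of time, from $(\omega,O)$ and the atoms of $\tilde\xi$ with marks at most $M\sup\rho$. Therefore

$$r'(t,y)=\Theta(t,y,r(t,y))$$

is predictable for the noise $\tilde\xi$ with private variable $(\omega,O)$. It selects from $\tilde\xi$ exactly the set $B_r$.

Where $r=0$ we have $r'=0$. Elsewhere,

$$\ell_\beta(r')=\ell_\beta(r)+(r'-r)\log(r/\beta)+r\,\ell(r'/r).$$

The middle term has mean zero by (A.6). The last term is at most $\int_0^r\ell(\rho)\,du$ by Jensen's inequality. So (A.5) gives $\mathsf E\ell_\beta(r')\le\mathsf E\ell_\beta(r)+2\theta$. By (A.5), (A.6) and Pinsker's inequality,

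$$\mathsf E|r'-r|\le\mathsf E\int_0^1|\rho-1|\,du\le2\sqrt\theta.$$

Finally, put $\tilde r=\min\{r',1\}$. As $\beta\le1$ and $H$ is increasing, this truncation increases neither the cost nor the distance from $r$. The bounds on $f$ follow from (A.4). □
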